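\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{hypothesis}[equation]{Hypothesis}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\rH}{\mathrm H}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Nij}{\mathcal N}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\supp}{supp}
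\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\title{Stable pairs and their descendents\\ on symplectic six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
This article defines Pandharipande--Thomas invariants, with arbitrary descendent insertions, for every closed symplectic $6$--manifold.
They depend only on the deformation class of the symplectic form, and they agree with the algebraic invariants for projective $3$--folds.
In particular, the entire descendent theory of stable pairs is a symplectic invariant, with no condition on the first Chern class.
The invariants come from a compact moduli space of stable pairs, each holomorphic for a complex structure which is defined near its support and depends on it.
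\end{abstract}

\section{Introduction}

\subsection{Stable pairs and symplectic topology}

A \emph{stable pair} on a complex $3$--fold $X$ is a pure one-dimensional coherent sheaf $F$ with compact support, together with a section whose cokernel has finite support.
If $X$ is projective, then the pairs with $[F]=\beta\in\rH_2(X;\ZZ)$ and $\chi(F)=n$ form a projective scheme $P_n(X,\beta)$.
It has a virtual class of complex dimension $v\coloneqq\langle c_1(X),\beta\rangle$ \cite{PT}.
The universal sheaf $\mathbb F$ defines classes
\[
  \tau_k(\gamma)\coloneqq\bigl(\ch_{k+2}(\mathbb F)\cup\gamma\bigr)/[X]
  \quad\text{for}\quad \gamma\in\rH^*(X;\QQ).
\]
The integrals of their products over the virtual class are the \emph{descendent Pandharipande--Thomas invariants}.
Those involving only $\tau_0$ are called \emph{primary}.

These numbers are conjectured to be equivalent to the descendent Gromov--Witten invariants \cite{MNOP,PP1}, and so should depend only on the symplectic manifold underlying $X$.
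Pandharipande and Pixton proved the conjecture for toric $3$--folds and for many complete intersections \cite{PP1,PP2}.
Pardon proved its primary case whenever $-K_X$ is nef \cite{Pardon}.
His method is based on the space of $1$--cycles.
He points out that it does not address descendents, and that a theory of stable pairs on almost complex manifolds is missing.
The basic obstacle is that a generic almost complex manifold has no non-constant holomorphic functions, even locally.

For $c_1(X,\omega)=0$, Doan and Walpuski propose to obtain such a theory by counting embedded pseudo-holomorphic curves with gauge-theoretic weights \cite{DW1}.
In \cite{DW2} they construct candidates for the weights of double covers; see also Bai and Swaminathan \cite{BS}.
The present article takes up their question for all symplectic $6$--manifolds and all insertions, and answers it by counting sheaves directly.

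The universal sheaf defines a map $P_n(X,\beta)\to\Map(X,\BU)$, and the $\tau_k(\gamma)$ are pulled back from classes on $\Map(X,\BU)$ given by the same formula.
The image of the virtual class in this mapping space therefore records all descendent invariants.

\begin{theorem}[see Section~\ref{Sec_Proof}]\label{Thm_Main}
Let $(X,\omega)$ be a closed symplectic $6$--manifold.
Let $0\neq\beta\in\rH_2(X;\ZZ)$ and $n\in\ZZ$.
Set $v\coloneqq\langle c_1(X,\omega),\beta\rangle$.
There is a class
\[
  \PT_{n,\beta}(X,\omega)\in\rH_{2v}\bigl(\Map(X,\BU);\ZZ\bigr)
\]
with the following properties:
\begin{enumerate}
\item It is natural under symplectomorphisms, and constant along every path of symplectic forms, cohomologous or not.
\item If $\omega$ tames a complex structure on $X$, for instance if $X$ is projective and $\omega$ is K\"ahler, then it is the image of $[P_n(X,\beta)]^\vir$.
\item If it is non-zero, then $\beta$ is represented by a $J$--holomorphic cycle for every almost complex structure $J$ tamed by $\omega$.
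\end{enumerate}
\end{theorem}

\begin{cor}\label{Cor_Invariance}
Let $X$ and $X'$ be smooth projective $3$--folds with K\"ahler forms $\omega$ and $\omega'$.
Let $f\colon X\to X'$ be a diffeomorphism such that $f^*\omega'$ and $\omega$ are joined by a path of symplectic forms.
For all $n$, $\beta\ne0$, $k_j\geq0$, and $\gamma_j\in\rH^*(X';\QQ)$,
\[
  \int_{[P_n(X,\beta)]^\vir}\prod_j\tau_{k_j}(f^*\gamma_j)
  =\int_{[P_n(X',f_*\beta)]^\vir}\prod_j\tau_{k_j}(\gamma_j).
\]
\end{cor}

By Grothendieck--Riemann--Roch, the same holds for the virtual Chern numbers of $P_n(X,\beta)$, and hence for its virtual Euler characteristic and elliptic genus.

\begin{example}
Let $E$ be a holomorphic vector bundle of rank $2$ on a smooth projective surface.
Its integral Chern classes determine it as a smooth bundle.
Interpolating between Chern connections shows that they also determine the symplectic deformation class of $\mathbf P(E)$.
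Therefore, they determine all descendent invariants of $\mathbf P(E)$.
\end{example}

\subsection{Complex structures which depend on the curve}

A stable pair involves only the complex structure near its support.
The obstruction to making an almost complex structure $J$ integrable is a $(0,2)$--form, and should be inessential near a curve.
This suggests the following construction.
Assign to each cycle $z$ finitely many moments $\int_z\eta\in\RR^N$, which locate it approximately.
For each $b\in\RR^N$ choose $J_b$ close to $J$ and integrable on a tube around the location described by $b$.
Count the solutions $(b,F)$ of
\begin{equation}\label{Eq_FixedPoint}
  F\text{ is a stable pair for }J_b
  \quad\text{and}\quad
  b=\int_{[F]}\eta.
\end{equation}

The difficulty is to keep the solutions away from the boundary of the tubes.
The closer $J_b$ is to $J$, the thinner the tubes become, so it is not enough to treat the $J$--holomorphic curves.
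One needs tubes of uniform width around \emph{all} nearly holomorphic curves of bounded area, whatever their genus, singularities, and multiplicities.
Section~\ref{Sec_Tubes} obtains these from a Riesz potential of the area measure.
The tubes are $2$--convex.
Section~\ref{Sec_Approximation} proves that an almost complex structure with small Nijenhuis tensor can be made integrable on a $2$--convex set.
Section~\ref{Sec_Invariants} applies this theorem a second time, to replace $(J_b)$ by a holomorphic family over an open subset of $\CC^N$.
Equation \eqref{Eq_FixedPoint} then cuts out a compact subset of a complex space which carries a virtual class.
Neither a genus bound nor an analysis of wall-crossing is required.

The idea of coupling the complex structure to the cycle by an equation like \eqref{Eq_FixedPoint} is Pardon's ``graph trick'' \cite[\S1.3]{Pardon}, which he uses to achieve transversality for complex $3$--folds.
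For zero-dimensional subschemes, complex structures depending on the cycle were used by Voisin \cite{Voisin} and Li \cite{Li}.
The analysis combines H\"ormander's estimate \cite{Hormander} with Moser's iteration \cite{Moser}.
Related schemes are used to find holomorphic coordinates for structures which are already integrable \cite{Webster,GS}.

As in \cite{Pardon}, the moduli space of stable pairs and its obstruction theory are needed for holomorphic families of open $3$--folds.
Pardon remarks that he knows no reference for the passage from the algebraic to the analytic setting.
Appendix~\ref{Sec_Analytic} explains it.

\begin{remark}
This article does not prove the descendent Gromov--Witten correspondence, nor does it compare $\PT_{n,\beta}$ with the weights of \cite{DW2}.
Ideal sheaves are not treated either, because their isolated points need not lie in the tubes.
\end{remark}

\section{Integrable approximation on $2$--convex sets}\label{Sec_Approximation}

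This section contains the analysis on which the construction rests.
It applies in every dimension.

\subsection{The approximation theorem}

\begin{definition}
Let $J$ be an almost complex structure on a Riemannian manifold $(M,g)$.
Its \textbf{Nijenhuis tensor} is $\Nij_J(\xi,\xi')\coloneqq[\xi,\xi']^{1,0}$, for $\xi,\xi'$ of type $(0,1)$.
The \textbf{Levi form} of $\varphi\in C^\infty(M,\RR)$ is the Hermitian form on $T^{1,0}M$ given by
\[
  H_J\varphi(e,\bar e')\coloneqq e\bar e'\varphi-[e,\bar e']^{0,1}\varphi.
\]
Denote by $\lambda_2(\varphi)$ the sum of its two smallest eigenvalues with respect to the Hermitian extension of $g$.
\end{definition}

Since $\lambda_2$ is the minimum of the traces over complex $2$--planes, it is superadditive.
An almost complex structure on an open subset of $X\times\CC^N$ is \textbf{fibred} if the projection to $\CC^N$ is holomorphic.

\begin{hypothesis}\label{Hyp}
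Let $X$ be a closed manifold and $N\geq0$.
Let $g=g_\zeta+|d\zeta|^2$ be a metric on $M\coloneqq X\times\CC^N$, with $(g_\zeta)$ a smooth family of metrics on $X$.
Let $U\subset M$ be open and relatively compact.
Let $J$ be a smooth fibred almost complex structure on $U$.
Let $\varphi\in C^\infty(U,\RR)$ and set $\Omega_t\coloneqq\{\varphi\leq t\}$.
Let $a'<a$.
Let $h$ be a holomorphic function of $\zeta\in\CC^N$, defined near $\Omega_a$, with nowhere dense zero set.
Suppose that there are constants $(C_m)_{m\geq0}$ such that:
\begin{enumerate}
\item The injectivity radius is at least $1/C_0$, and $\int_Me^{-d(x,\cdot)}\leq C_0$ for every $x$.
The $m$--th covariant derivatives of the curvature and of the orthogonal projection onto $TX$ are bounded by $C_m$.
\item $\Omega_a$ is compact, $U$ contains its $1$--neighbourhood, and $|\nabla^mJ|\leq C_m$ on $U$.
\item On $\Omega_a$, $\Nij_J=hF_0$ with $F_0$ smooth, and $|\nabla^m\varphi|,|\nabla^mh|,|\nabla^mF_0|\leq C_m$.
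\item On $\Omega_a$, $\lambda_2(\varphi)\geq1/C_0$.
\end{enumerate}
\end{hypothesis}

\begin{theorem}\label{Thm_Approximation}
Assume Hypothesis~\ref{Hyp} and let $k\geq2$.
There is a $\delta_0>0$, depending only on $k$, $\dim M$, $a$, $a'$, and $(C_m)$, with the following property.
If $|F_0|\leq\delta$ on $\Omega_a$ with $0<\delta\leq\delta_0$, then there is a smooth fibred almost complex structure $J'$ on $U$ such that:
\begin{enumerate}
\item $J'$ is integrable near $\Omega_{a'}$, and $\|J'-J\|_{C^k}\leq\delta^{1/2}$.
\item $J'=J$ outside of $\Omega_a$ and on $\{h=0\}$. If $F_0=0$, then $J'=J$.
\end{enumerate}
For $N=0$, $U=X$, and $h=1$, the rule producing $J'$ does not refer to $(C_m)$.
It is continuous in $(g,J,\varphi,\delta)$, in the $C^\infty$ topology, on any set of data satisfying the above with common constants.
\end{theorem}

The proof occupies the rest of the section.
The constants implicit in $\lesssim$ are independent of $\delta$ and of the scale $\tau$ introduced below, and are uniform over all data with the given $(C_m)$.

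\subsection{The Maurer--Cartan equation}

Let $V\subset T^{1,0}U$ be the subbundle of vectors tangent to $X$.
Set $\mathcal A^q\coloneqq\Omega^{0,q}(U,V)$.
For a small $\mu\in\mathcal A^1$ define
\[
  \iota\xi\coloneqq\xi+\mu\xi\quad(\xi\in T^{0,1}U)
  \qquad\text{and}\qquad
  \Theta w\coloneqq w^{1,0}-\mu w^{0,1}\quad(w\in T_\CC U).
\]
Thus $w=\Theta w+\iota w^{0,1}$.
The image of $\iota$ is the $(0,1)$--tangent bundle of a fibred almost complex structure $J_\mu$.
Set
\[
  \MC_\mu(\xi,\xi')\coloneqq\Theta[\iota\xi,\iota\xi'],\qquad
  [\xi,\xi']_\mu\coloneqq[\iota\xi,\iota\xi']^{0,1},\qquad
  \nabla^\mu_\xi w\coloneqq\Theta[\iota\xi,w]\quad(w\in\mathcal A^0).
\]
The first and the last take values in $V$, because $\iota\xi$ and $w$ annihilate the holomorphic coordinates on $\CC^N$.
By Newlander--Nirenberg, $J_\mu$ is integrable if and only if $\MC_\mu=0$.
Define $D_\mu\colon\mathcal A^q\to\mathcal A^{q+1}$ by Cartan's formula for the exterior covariant derivative, using $\nabla^\mu$ and $[\cdot,\cdot]_\mu$.

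\begin{prop}\label{Prop_MC}
The derivative of $\mu\mapsto\MC_\mu$ is $D_\mu$, and $D_\mu\MC_\mu=0$.
The operator $D_\mu^2$ has order at most one.
Its coefficients are linear in $\MC_\mu$ and $\nabla\MC_\mu$, with factors which are polynomial in $\mu$ and $\nabla\mu$.
\end{prop}

\begin{proof}
The derivative in the direction $\dot\mu$ is
$\nabla^\mu_\xi(\dot\mu\xi')-\nabla^\mu_{\xi'}(\dot\mu\xi)-\dot\mu[\xi,\xi']_\mu$, as claimed.
Next,
\begin{equation}\label{Eq_Anchor}
  [\iota\xi,\iota\xi']-\iota[\xi,\xi']_\mu=\MC_\mu(\xi,\xi').
\end{equation}
Insert this into the Jacobi identity for $\iota\xi_1,\iota\xi_2,\iota\xi_3$.
Applying $\Theta$ gives $D_\mu\MC_\mu=0$.
Taking the $(0,1)$--part shows that the Jacobiator of $[\cdot,\cdot]_\mu$ is $-\sum_{\rm cyc}[\iota\xi_1,\MC_\mu(\xi_2,\xi_3)]^{0,1}$.
The Jacobi identity for $\iota\xi,\iota\xi',w$ shows that the curvature of $\nabla^\mu$, applied to $w$, is
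\[
  \Theta[\MC_\mu(\xi,\xi'),w]-\MC_\mu(\xi,[\iota\xi',w]^{0,1})+\MC_\mu(\xi',[\iota\xi,w]^{0,1}).
\]
Cartan's formula expresses $D_\mu^2$ linearly in terms of the Jacobiator, the curvature, and \eqref{Eq_Anchor}.
\end{proof}

The structure $J'$ will be $J_{h\nu}$, with $\nu\in\mathcal A^1$ supported in $\Omega_a$.
Both $T^{0,1}U$ and $V$ annihilate $h$.
Therefore, $D_{h\nu}$ commutes with $h$ and
\[
  \MC_{h\nu}=hF(\nu)\quad\text{on }\Omega_a,
\]
where $F(\nu)-F_0$ is a polynomial in $h$, $\nu$, and $\nabla\nu$.
By Proposition~\ref{Prop_MC},
\begin{equation}\label{Eq_Bianchi}
  F'(\nu)=D_{h\nu}\quad\text{and}\quad D_{h\nu}F(\nu)=0.
\end{equation}

\subsection{The weighted estimate}

H\"ormander's basic estimate \cite{Hormander} does not require integrability.
The proof is recalled because the error term has to be independent of the weight.
Let $(\xi_j)$ be a local unitary frame of $T^{0,1}U$ and set $\bar e_j\coloneqq\iota\xi_j$.
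Denote by $\ell_q(\psi)$ the sum of the $q$ smallest eigenvalues of the matrix $H_{J_\mu}\psi(e_k,\bar e_j)$.

\begin{prop}\label{Prop_Bochner}
There are $\epsilon_0,C>0$ such that the following hold if $\|\mu\|_{C^2}\leq\epsilon_0$:
\begin{enumerate}
\item For $\psi\in C^\infty(U,\RR)$, $D_\psi\coloneqq e^{-\psi}D_\mu e^\psi$, and $u\in\mathcal A^q$ with compact support,
\[
  \|D_\psi u\|_{L^2}^2+\|D_\psi^*u\|_{L^2}^2\geq\int(\ell_q(\psi)-C)|u|^2.
\]
\item If $q\geq2$ and $f',f''\geq0$, then $\ell_q(f\circ\varphi)\gtrsim f'\circ\varphi$ on $\Omega_a$.
\end{enumerate}
\end{prop}

\begin{proof}
A quadratic partition of unity changes the left-hand side of (1) by $O(\|u\|^2)$.
It therefore suffices to work in local unitary frames.
Let $\epsilon_j$ be exterior multiplication by the $j$--th dual basis vector.
Let $A_j\coloneqq\bar e_j+(\bar e_j\psi)$ act on components.
Then $D_\psi=\sum_j\epsilon_jA_j+O(1)$ and $A_j^*=-e_j+(e_j\psi)+O(1)$.
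The anticommutation relations give
\[
  \Bigl\|\sum_j\epsilon_jA_ju\Bigr\|^2+\Bigl\|\sum_j\epsilon_j^*A_j^*u\Bigr\|^2
  =\sum_j\|A_ju\|^2+\sum_{j,k}\langle[A_j,A_k^*]\epsilon_k^*u,\epsilon_j^*u\rangle.
\]
Expand $[e_k,\bar e_j]$ in the frame $(e_l,\bar e_l)$, and replace $\bar e_l$ and $e_l$ by their expressions in $A_l$ and $A_l^*$.
This yields
\[
  [A_j,A_k^*]=2H_{J_\mu}\psi(e_k,\bar e_j)+\sum_l(c_{jkl}A_l+c'_{jkl}A_l^*)+O(1),
\]
with $c_{jkl}$ and $c'_{jkl}$ bounded in $C^1$ and independent of $\psi$.
Once $A_l^*$ is moved to the other side of the inner product, the middle terms contribute at most a constant times $\|u\|(\|u\|+\sum_l\|A_lu\|)$.
Absorbing this into $\sum_j\|A_ju\|^2$ proves (1).

The chain rule gives $H(f\circ\varphi)\geq(f'\circ\varphi)H\varphi$.
For small $\epsilon_0$, Hypothesis~\ref{Hyp} gives $\ell_2(\varphi)\geq1/(2C_0)$.
All eigenvalues except possibly the smallest are then positive, so $\ell_q(\varphi)\geq\ell_2(\varphi)$.
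This proves (2).
\end{proof}

\subsection{The Newton step}

\begin{prop}\label{Prop_Step}
There is a $c>0$, depending only on $\dim M$, such that the following holds for any constants $(K_m)$ and $L\geq c$, and all sufficiently small $\tau>0$.
Let $t\leq a$.
Suppose that $\nu\in\mathcal A^1$ is supported in $\Omega_a$ and
\begin{equation}\label{Eq_Induction}
  \|h\nu\|_{C^2}\leq\epsilon_0,\qquad
  \|\nu\|_{C^{m+1}}\leq K_m\tau^{-m}\ \ (m\geq0),\qquad
  |F(\nu)|\leq\tau^L\ \text{ on }\Omega_t.
\end{equation}
Then there is a $v\in\mathcal A^1$, supported in $\Omega_{t-5\tau}$, with
\[
  \|v\|_{C^m}\lesssim_m\tau^{L-c-m}
  \quad\text{and}\quad
  |D_{h\nu}v+F(\nu)|\lesssim\tau^{2L-c}\ \text{ on }\Omega_{t-6\tau}.
\]
The implicit constants may depend on $L$ and $(K_m)$, but $v$ does not.
If $F(\nu)=0$ on $\Omega_t$, then $v=0$.
\end{prop}

\begin{proof}
Abbreviate $F=F(\nu)$, $D=D_{h\nu}$, and $\Omega(j)=\Omega_{t-j\tau}$.
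The value of $c$ may increase from line to line.
Balls of radius a small multiple of $\tau$ centred in $\Omega(j+1)$ lie in $\Omega(j)$.
Interpolation on such balls between $|F|\leq\tau^L$ and $|\nabla^mF|\lesssim_m\tau^{-m}$ gives
\begin{equation}\label{Eq_F}
  |\nabla^mF|\lesssim_m\tau^{L-1-m}\quad\text{on }\Omega(1).
\end{equation}

\emph{Step 1. Construction of $v$.}
Fix a cut-off function $\chi\colon\RR\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.
The function $\chi_j\coloneqq\chi((\varphi-t)/\tau+j)$ equals $1$ on $\Omega(j)$ and is supported in $\Omega(j-1)$.
Fix a smooth convex function $f$ with $f=0$ on $(-\infty,-4]$ and $f'=1$ on $[-3,\infty)$.
Set
\[
  \kappa\coloneqq|\log\tau|^{1/2},\qquad
  \psi\coloneqq\chi_1\cdot\Bigl(\kappa\varphi+\tau^{-5}f\bigl(\tfrac{\varphi-t}{\tau}\bigr)\Bigr),\qquad
  W\coloneqq\tau^{-8}(1-\chi_2).
\]
For small $\tau$, $e^{-\psi}\leq\tau^{-1}$ everywhere.
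On $\Omega(4)$, $\psi=\kappa\varphi$ and $e^\psi\leq\tau^{-1}$.
By Proposition~\ref{Prop_Bochner}(2), for $q\geq2$,
\begin{equation}\label{Eq_Potential}
  \ell_q(\psi)\gtrsim\kappa\ \text{ on }\Omega(1)
  \quad\text{and}\quad
  \ell_q(\psi)\gtrsim\tau^{-6}\ \text{ on }\Omega(1)\setminus\Omega(3).
\end{equation}
Outside of $\Omega(1)$, $|\ell_q(\psi)|\lesssim\tau^{-7}$ and $W=\tau^{-8}$.
Set $\Box\coloneqq D_\psi D_\psi^*+D_\psi^*D_\psi$.
It follows that $\Box+W\gtrsim\kappa$ on compactly supported elements of $\mathcal A^2$.
Since $\Box$ is elliptic, there is a unique $u\in\mathcal A^2$, in the domain of the Friedrichs extension on $U$, with
\[
  (\Box+W)u=e^{-\psi}\chi_2F.
\]
Set $v\coloneqq-\chi_6e^\psi D_\psi^*u$ and $y\coloneqq D_\psi u$.
On $\Omega(6)$,
\begin{equation}\label{Eq_Error}
  Dv+F=e^\psi D_\psi^*y.
\end{equation}

\emph{Step 2. Estimates for $u$ and $v$.}
For a real Lipschitz function $\rho$, integration by parts gives
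\begin{equation}\label{Eq_IMS}
  \|D_\psi(\rho u)\|^2+\|D_\psi^*(\rho u)\|^2
  =\Re\langle\rho\Box u,\rho u\rangle+O\bigl(\bigl\||d\rho|\,u\bigr\|^2\bigr).
\end{equation}
Take $\rho=e^{-d(x,\cdot)}$ and add $\langle W\rho u,\rho u\rangle$ to both sides.
Since $\kappa$ is large, the error is absorbed and
\[
  \|\rho u\|_{L^2}\lesssim\|\rho e^{-\psi}\chi_2F\|_{L^2}\lesssim\tau^{L-1},
\]
uniformly in $x$.
When a ball of radius $\tau^6$ is rescaled to unit size, $\tau^{12}(\Box+W)$ becomes uniformly elliptic with coefficients bounded in every $C^m$.
Interior estimates and \eqref{Eq_F} therefore give
\begin{equation}\label{Eq_u}
  |u|+|\nabla u|+|\nabla^2u|+|y|\lesssim\tau^{L-c}\quad\text{on }\Omega(0).
\end{equation}
Inside $\Omega(4)$ the same argument applies on balls of radius comparable to $\tau$.
It gives $|\nabla^mu|\lesssim_m\tau^{L-c-m}$ on $\Omega(5)$, with $c$ independent of $m$.
This proves the bound for $v$.

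\emph{Step 3. Estimate for the error.}
On $\Omega(2)$, $\Box u=e^{-\psi}F$.
By \eqref{Eq_Bianchi}, $D_\psi\Box u=0$ there, and so
\[
  \Box y=(D_\psi^*D_\psi^2-D_\psi^2D_\psi^*)u.
\]
By Proposition~\ref{Prop_MC} and \eqref{Eq_F}, the operator on the right has order two and coefficients $O(\tau^{L-c})$.
Hence $|\Box y|\lesssim\tau^{2L-c}$ on $\Omega(2)$.

Apply \eqref{Eq_IMS} to $y$, with $\rho=\chi_3^p\,e^{-d(x,\cdot)}$ and $p\coloneqq\lceil1/\tau\rceil$.
This function is supported in $\Omega(2)$.
On $\Omega(3)$, $|d\rho|\leq\rho$.
At the other points with $\chi_3\geq\frac12$, $|d\rho|^2\lesssim\tau^{-4}\rho^2$.
In both cases the error in \eqref{Eq_IMS} is absorbed using Proposition~\ref{Prop_Bochner}(1) and \eqref{Eq_Potential}.
Where $\chi_3\leq\frac12$,
\[
  |d\rho|\lesssim\tau^{-2}2^{-p}e^{-d(x,\cdot)}\lesssim\tau^{L}e^{-d(x,\cdot)}.
\]
Together with \eqref{Eq_u}, this gives $\|\rho y\|_{L^2}\lesssim\tau^{2L-c}$, uniformly in $x$.
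By interior estimates, $|y|+|\nabla y|\lesssim\tau^{2L-c}$ on $\Omega(5)$.
The assertion follows from \eqref{Eq_Error}.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_Approximation}}

Define smoothing operators $S_\tau$ on $\mathcal A^1$ by convolving at scale $\tau$ in normal coordinates, using parallel transport of tensors, and projecting to $\Lambda^{0,1}\otimes V$.
The kernel is a fixed radial Schwartz function of integral one with vanishing higher moments, smoothly truncated at distance $\tau^{1/2}$ after rescaling.
These operators depend continuously on $(g,J,\tau)$.
For sections supported in $\Omega_a$ they satisfy the usual estimates
\[
  \|S_\tau v\|_{C^{l+m}}\lesssim\tau^{-m}\|v\|_{C^l}
  \quad\text{and}\quad
  \|S_\tau v-v\|_{C^l}\lesssim\tau^m\|v\|_{C^{l+m}}.
\]

Set $L\coloneqq4c+2k+8$, $\tau_0\coloneqq\delta^{1/L}$, $t_0\coloneqq a$, and $\nu_0\coloneqq0$.
Given $(\nu_j,\tau_j,t_j)$ satisfying \eqref{Eq_Induction}, let $v_j$ and $\chi_5$ be as in Proposition~\ref{Prop_Step} and its proof.
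Define
\[
  \tau_{j+1}\coloneqq\tau_j^{3/2},\qquad
  t_{j+1}\coloneqq t_j-6\tau_j,\qquad
  w_j\coloneqq\chi_5S_{\tau_{j+1}}v_j,\qquad
  \nu_{j+1}\coloneqq\nu_j+w_j.
\]
The smoothing estimates provide constants $K_m$, depending only on the bounds in Hypothesis~\ref{Hyp}, with
\[
  \|w_j\|_{C^{m+1}}\leq K_m\tau_{j+1}^{-m}\cdot\tau_j^{-1}\|v_j\|_{C^1}.
\]
Use these constants in \eqref{Eq_Induction}.
Moreover,
\begin{equation}\label{Eq_w}
  \|w_j\|_{C^m}\lesssim_m\tau_j^{L-c-m}.
\end{equation}
If $\delta_0$ is small, then $\sum_j\tau_j^{-1}\|v_j\|_{C^1}\leq1$ and $\sum_j\|hw_j\|_{C^2}\leq\epsilon_0$.
Thus the first two conditions in \eqref{Eq_Induction} persist.

Since $\chi_5v_j=v_j$,
\[
  \|w_j-v_j\|_{C^1}\lesssim_m\tau_j^{-1}\tau_{j+1}^m\tau_j^{L-c-m-1}.
\]
For large $m$ this is $O(\tau_j^{2L})$.
By \eqref{Eq_Bianchi} and Taylor's theorem, on $\Omega_{t_{j+1}}$,
\[
  |F(\nu_{j+1})|\lesssim\tau_j^{2L-c}+\|w_j-v_j\|_{C^1}+\|w_j\|_{C^1}^2\lesssim\tau_j^{2L-2c-2}.
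\]
As $2L-2c-2>\frac32(L+1)$, it follows that
\begin{equation}\label{Eq_Gain}
  |F(\nu_{j+1})|\leq\tau_{j+1}^{L+1}\quad\text{on }\Omega_{t_{j+1}}
\end{equation}
if $\delta_0$ is small.
This closes the induction.

The construction of $v_j$ does not involve the exponent.
Therefore, \eqref{Eq_Gain} can be applied with $L+1$ in place of $L$ once $j$ is large, and so on.
Consequently, \eqref{Eq_w} holds with any exponent in place of $L$ for all sufficiently large $j$.
Thus $(\nu_j)$ converges in $C^\infty$, uniformly in the data, to a limit $\nu$.

Set $J'\coloneqq J_{h\nu}$.
For small $\delta_0$, $6\sum_j\tau_j<a-a'$; hence $F(\nu)=0$ near $\Omega_{a'}$.
Also $\|J'-J\|_{C^k}\lesssim\tau_0^{L-c-k}$ and $L-c-k>L/2$.
This proves (1), and (2) holds by construction.
If $U=X$, then each step inverts an elliptic operator on a closed manifold and is continuous in the data.
By uniform convergence, so is $J'$.
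\qed

\section{Tubes around pseudo-holomorphic cycles}\label{Sec_Tubes}

From now on $X$ is a closed $6$--manifold and $0\neq\beta\in\rH_2(X;\ZZ)$.
This section constructs the family $(J_b)$ which appears in \eqref{Eq_FixedPoint}.

\subsection{Tube systems}

A \textbf{$J$--holomorphic cycle} is a current $z=u_*[\Sigma]$, where $\Sigma$ is a closed, possibly disconnected Riemann surface and $u\colon\Sigma\to X$ is $J$--holomorphic and non-constant on every component.

\begin{definition}\label{Def_System}
A \textbf{tube system} consists of a symplectic form $\omega$, a Riemannian metric $g$, a form $\eta\in\Omega^2(X,\RR^N)$, and a family $(J_b,\varphi_b)_{b\in\RR^N}$ of $\omega$--tame almost complex structures and real functions on $X$.
The family is continuous in the $C^\infty$ topology, and the following are required:
\begin{enumerate}
\item The sets $T_c\coloneqq\{(x,b)\in X\times\RR^N:\varphi_b(x)\leq c\}$ are compact.
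\item On $T_3$, $\Nij_{J_b}=0$, and $\lambda_2(\varphi_b)>0$ with respect to $J_b$ and $g$.
\item There is an $\epsilon>0$ such that: if $\|J'-J_b\|_{C^0}\leq\epsilon$ and $z$ is a $J'$--holomorphic cycle of class $\beta$ with $\int_z\eta=b$, then $\varphi_b\leq0$ on $\supp z$.
\end{enumerate}
A \textbf{homotopy} is a continuous path of tube systems with a common $\epsilon$, along which each $T_c$ stays in a compact set.
If $\eta$ takes values in a coordinate subspace of $\RR^N$, then confining $b$ to this subspace gives a tube system, its \textbf{restriction}.
\textbf{Equivalence} of tube systems is generated by homotopy and restriction.
\end{definition}

\begin{theorem}\label{Thm_Systems}
Every symplectic form $\omega$ on $X$ determines a class of \textbf{standard} tube systems, natural under symplectomorphisms, such that:
\begin{enumerate}
\item For every $J$ tamed by $\omega$ there are standard systems with $\sup_b\|J_b-J\|_{C^0}$ arbitrarily small.
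If $J$ is integrable, then there is one with $J_b=J$ for every $b$.
\item Standard systems for the two ends of a path of symplectic forms are equivalent.
\end{enumerate}
\end{theorem}

The proof needs two preparations.
Fix $\omega$ and a tame $J$.
Let $g$ be the symmetric part of $\omega(\cdot,J\cdot)$; it is $J$--invariant.
Set $g_r\coloneqq r^{-2}g$ and $E\coloneqq\langle[\omega],\beta\rangle$.
Distances and balls refer to $g$.

\subsection{Density bounds}

For a cycle $z=u_*[\Sigma]$ which is holomorphic for a tame structure, let $m_z$ be the push-forward of the measure $u^*\omega$.

\begin{prop}\label{Prop_Density}
There is an $A\geq1$ such that the following holds for all sufficiently small $r>0$.
If $\|J'-J\|_{C^0}\leq2r^{1/4}$ and $z$ is a $J'$--holomorphic cycle of class $\beta$, then:
\begin{enumerate}
\item $m_z(B_{3r}(x))\leq Ar^2$ for every $x\in X$.
\item $m_z(B_\rho(x))\geq\rho^2/A$ for every $x\in\supp z$ and $\rho\leq r$.
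\end{enumerate}
\end{prop}

\begin{proof}
The measure $m_z$ is uniformly comparable to area.
Assertion (2) is the monotonicity lemma \cite[Proposition 4.3.1]{Sikorav}, whose constants involve only $g$, $\omega$, and $C^0$ taming bounds.

To prove (1), choose normal coordinates $y\in\CC^3$ at $x$ which are unitary at the origin.
The standard symplectic form $\omega_0$ has a primitive of norm $|y|/2$.
On $B_\rho(x)$, $|J'-i|\lesssim r^{1/4}+\rho$.
Hence, for $\rho$ below a fixed $\rho_0$, $u^*\omega_0$ is at least $1-C(r^{1/4}+\rho)$ times the Euclidean area form.
The function $\alpha(\rho)\coloneqq\int_{u^{-1}(B_\rho(x))}u^*\omega_0$ is thus non-decreasing and comparable to $m_z(B_\rho(x))$.
By Stokes' theorem and the coarea formula, for almost every $\rho$,
\[
  \alpha(\rho)\leq\frac\rho2\bigl(1+C(r^{1/4}+\rho)\bigr)\alpha'(\rho).
\]
Integrate $\alpha'/\alpha$ from $3r$ to $\rho_0$.
Since $r^{1/4}|\log r|$ is bounded, $\alpha(3r)\lesssim r^2\alpha(\rho_0)\lesssim Er^2$.
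\end{proof}

\subsection{A $2$--convex potential}

Fix a cut-off function $\vartheta\colon[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.
For $\sigma\in(0,\frac12]$ and a positive measure $m$ on $X$ set
\[
  G_\sigma(s)\coloneqq\vartheta(s)\Bigl(\frac1{\sigma^2+s^2}+\frac1{\sqrt{\sigma^2+s^2}}\Bigr)
  \quad\text{and}\quad
  R_m(x)\coloneqq\frac1{Ar^2}\int_XG_\sigma\Bigl(\frac{d(x,y)}r\Bigr)\,dm(y).
\]
In the limit $\sigma\to0$, the first summand has a divergent integral over every surface through the origin, and its negative is weakly $2$--convex.
The second summand supplies strict convexity.

\begin{prop}\label{Prop_Potential}
There is an absolute constant $c_0$ such that the following holds for every $\sigma$ and all sufficiently small $r$.
If $m(B_r(x))\leq Ar^2$ for every $x$, then
\[
  \varphi_m\coloneqq4c_0+8-R_m
\]
is bounded in every $C^k$ norm of $g_r$, uniformly in $m$ and $r$.
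Moreover, $\lambda_2(\varphi_m)\geq1$ on $\{\varphi_m\leq4\}$, with respect to $J$ and $g_r$.
\end{prop}

\begin{proof}
The bounds follow by differentiating under the integral.
On $\CC^3$ set $Q\coloneqq\sigma^2+|y|^2$.
For $0<p\leq1$,
\[
  \partial_j\bar\partial_k(-Q^{-p})=pQ^{-p-1}\delta_{jk}-p(p+1)Q^{-p-2}\bar y_jy_k.
\]
Therefore, $\lambda_2(-Q^{-p})\geq2p(1-p)Q^{-p-1}$.
For $|y|\leq\frac12$, $Q\leq1$ and hence
\[
  \lambda_2\bigl(-G_\sigma(|y|)\bigr)\geq\tfrac12Q^{-3/2}\geq\tfrac14G_\sigma(|y|).
\]
For $\frac12\leq|y|\leq1$, $G_\sigma(|y|)$ is bounded in $C^2$ independently of $\sigma$.
Thus $\lambda_2(-G_\sigma)\geq\frac14G_\sigma-(c_0-1)$ on the unit ball, for an absolute constant $c_0$.

As $r\to0$, the unit balls of $(X,g_r,J)$ converge smoothly and uniformly to the unit ball of $\CC^3$.
For small $r$ the last inequality therefore holds on them, with $c_0$ in place of $c_0-1$.
By superadditivity,
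\[
  \lambda_2(\varphi_m)(x)\geq\tfrac14R_m(x)-c_0\frac{m(B_r(x))}{Ar^2}\geq\tfrac14R_m(x)-c_0.
\]
If $\varphi_m(x)\leq4$, then the right-hand side is at least $1$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_Systems}}

Choose $J$, and $A$ as in Proposition~\ref{Prop_Density}.
Choose $\sigma$ so small that
\begin{equation}\label{Eq_Sigma}
  \frac1{A^2}\int_0^{1/2}\frac{2s^3}{(\sigma^2+s^2)^2}\,ds\geq4c_0+9.
\end{equation}
Let $r$ be so small that the above propositions, and the finitely many smallness conditions below, hold for $r$ and all smaller values.
If $z$ is as in Proposition~\ref{Prop_Density}, then part (2) of that proposition and integration by parts bound $R_{m_z}$ on $\supp z$ from below by the left-hand side of \eqref{Eq_Sigma}.
Thus
\begin{equation}\label{Eq_Inside}
  \varphi_{m_z}\leq-1\quad\text{on }\supp z.
\end{equation}

Choose a smooth partition of unity $(\rho_j)_{j=1}^N$ and points $x_j$ with $\supp\rho_j\subset B_\varrho(x_j)$, where
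\[
  \varrho\leq r\quad\text{and}\quad\operatorname{Lip}(G_\sigma)\,|E|\,\varrho\leq Ar^3.
\]
Set $\eta\coloneqq(\rho_1\omega,\ldots,\rho_N\omega)$.
For $b\in\RR^N$ set $b_j^+\coloneqq\max\{b_j,0\}$ and
\[
  \theta(b)\coloneqq\sup_{x\in X}\frac1{Ar^2}\sum_jb_j^+\,\vartheta\Bigl(\frac{d(x,x_j)}{2r}\Bigr),
  \qquad
  m_b\coloneqq\frac{\sum_jb_j^+\delta_{x_j}}{\max\{1,\theta(b)\}}.
\]
Every $m_b$ satisfies the assumption of Proposition~\ref{Prop_Potential}.
Hence $(X,g_r,J,\varphi_{m_b})$ satisfies Hypothesis~\ref{Hyp}, without a factor $\CC^N$ and with $h=1$, $a=4$, $a'=3$.
The constants are independent of $b$ and $r$.
Moreover, $|\Nij_J|_{g_r}=O(r)$.
Let $J_b$ be the output of Theorem~\ref{Thm_Approximation} for $k=2$ and $\delta=r^{1/2}$.
It is continuous in $b$ and
\[
  \|J_b-J\|_{C^2(g_r)}\leq r^{1/4}.
\]
Finally, set
\[
  \varphi_b\coloneqq\varphi_{m_b}+\max\Bigl\{0,\sum_j|b_j|-E\Bigr\}.
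\]

For small $r$, $(\omega,g_r,\eta,J_b,\varphi_b)$ is a tube system.
Indeed, Definition~\ref{Def_System}(1) is clear.
Tameness and the positivity of $\lambda_2$ pass from $J$ to $J_b$, which gives (2).
To verify (3), take $\epsilon=r^{1/4}$, so that Proposition~\ref{Prop_Density} applies to $z$.
If $b=\int_z\eta$, then $b_j\geq0$, $\sum_jb_j=E$, and $\theta(b)\leq1$.
Thus $m_b$ arises from $m_z$ by moving mass a distance at most $\varrho$.
By the choice of $\varrho$, $|\varphi_b-\varphi_{m_z}|\leq1$, and (3) follows from \eqref{Eq_Inside}.

The systems obtained in this way are the standard ones.
Assertion (1) of the theorem holds by construction.

To prove assertion (2), first compare two partitions $(\rho_j)$ and $(\rho'_l)$, with the other choices fixed.
The functions $(1-t)\rho_j$ and $t\rho'_l$ form a path of admissible partitions.
The ends of the resulting homotopy restrict to the two given systems.
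Therefore, the partition is immaterial.

Now consider a path of symplectic forms, and join the chosen almost complex structures by a path of tame ones.
The constant $A$ and the thresholds for $r$ can be taken uniform on compact families of the remaining data.
At each end decrease $r$, then decrease $\sigma$, then increase $A$, so as to reach common values which are admissible along the whole path.
Then move $(\omega,J)$.
One sufficiently fine partition serves throughout.
By the continuity in Theorem~\ref{Thm_Approximation}, this is a homotopy.
\qed

\section{Invariants from stable pairs}\label{Sec_Invariants}

A tube system depends only continuously on real parameters, whereas the virtual class requires a holomorphic family.
This section bridges the gap and then defines the invariant.

\subsection{Holomorphic models}

Given a tube system, let $\Gamma\subset\RR^N\subset\CC^N$ be the projection of $T_3$.

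\begin{definition}
A \textbf{model} is a smooth fibred almost complex structure $I$, defined near $X\times\Gamma\subset X\times\CC^N$ and integrable near $T_2$.
Its restriction to $X\times\{b\}$ is denoted by $I_b$.
A sequence of models $(I^j)$ \textbf{converges} if $I^j_b\to J_b$ in $C^\infty(X)$, uniformly in $b\in\Gamma$.
\end{definition}

Given a homotopy, reparametrise it to be constant near $t=0$ and $t=1$, and extend it constantly to $t\in\RR$.
Add $\dist(t,[0,1])$ to $\varphi_{b,t}$.
This defines compact sets $\tilde T_c\subset X\times\RR^{N+1}$ and $\tilde\Gamma\subset\RR^{N+1}$ as before.

\begin{prop}\label{Prop_Models}\leavevmode
\begin{enumerate}
\item Every tube system has a convergent sequence of models.
\item Given a homotopy and convergent sequences of models for its ends, there are, for large $j$, smooth fibred almost complex structures $\tilde I^j$ near $X\times\tilde\Gamma\subset X\times\CC^{N+1}$ with the following properties.
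They are integrable near $\tilde T_0$, they restrict to the given models over $t=0$ and $t=1$, and $\tilde I^j_{b,t}\to J_{b,t}$ uniformly on $\tilde\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
The substitution $b=s\zeta$, with $s>0$, changes a fibred structure by
\[
  \begin{pmatrix}I_b&\alpha_b\\0&i\end{pmatrix}
  \longmapsto
  \begin{pmatrix}I_{s\zeta}&s\alpha_{s\zeta}\\0&i\end{pmatrix}.
\]
For small $s$, its Nijenhuis tensor is close to that of the fibres.
The idea is to apply Theorem~\ref{Thm_Approximation} in the coordinate $\zeta$, with $N$ fixed and $s\to0$.

To prove (1), choose smooth families $(J^j_b,\varphi^j_b)$ which converge to $(J_b,\varphi_b)$ in $C^\infty(X)$, locally uniformly in $b$.
They are obtained by mollifying in $b$ and applying the retraction $B\mapsto B(-B^2)^{-1/2}$ onto almost complex structures.
Set $\hat I^j\coloneqq J^j_{\Re b}\oplus i$.
In the coordinate $\zeta$ use the metric $g+|d\zeta|^2$, and set
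\[
  U\coloneqq X\times\{\dist(\zeta,s^{-1}\Gamma)<2\}
  \quad\text{and}\quad
  \Phi(x,\zeta)\coloneqq\varphi^j_{s\Re\zeta}(x)+\Lambda|\Im\zeta|^2.
\]
Here $\Lambda$ is fixed so large that $\Lambda-1$ bounds the Levi forms of $\varphi_b$ on $T_3$, and that $\Phi\leq3$ implies $|\Im\zeta|\leq\frac12$.

Choose $s=s_j\to0$ so small that the following quantities are at most $1/j$ on $U$:
the $C^j$ norm of the off-diagonal block;
the $C^j$ distance of each fibre structure from the one over a nearest point of $\Gamma$;
and every derivative of order at most $j$ of $\hat I^j$ and $\varphi^j_{s\Re\zeta}$ which involves $\zeta$.

For large $j$, a point with $\Phi\leq\frac52$ has $(x,s\Re\zeta)\in T_3$.
On this sublevel set the Nijenhuis tensor tends to zero.
The Levi form of $\Phi$ differs from $H_{J_b}\varphi_b\oplus\Lambda$ by $o(1)$, so $\lambda_2(\Phi)$ has a positive lower bound.
Therefore, Hypothesis~\ref{Hyp} holds with $a=\frac52$, $a'=\frac94$, $h=1$, and constants independent of $j$.
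Apply Theorem~\ref{Thm_Approximation} with $\delta_j\to0$, and with $k_j\to\infty$ sufficiently slowly.
Returning to the coordinate $b$ proves (1).

To prove (2), replace the path of metrics by a nearby smooth one, constant outside of $[0,1]$.
Take $\hat I^j$ to be the product of the given model with $\CC$ when $\Re t$ is near $0$ or $1$, and $J^j_{\Re b,\Re t}\oplus i$ away from these values.
The transitions are made where the homotopy is constant.
First cut off the off-diagonal block.
Then interpolate linearly between the two nearby fibre structures and apply the above retraction.

Substitute $(b,t)=s(\zeta,\zeta_0)$ and argue as before, with $a=\frac32$ and $a'=1$.
The given models are integrable near $T_2$.
Hence, if $s_j$ is small enough, the Nijenhuis tensor vanishes on the part of $\{\Phi\leq\frac32\}$ where $\Re t$ is near $0$ or $1$.
Set
\[
  h\coloneqq\tanh(\zeta_0)\tanh(\zeta_0-1/s).
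\]
On the strip $|\Im\zeta_0|\leq\frac12$, this function and its derivatives are bounded independently of $s$.
On $\{\Phi\leq\frac32\}$, $|h|\geq\frac12$ wherever the Nijenhuis tensor is non-zero.
Thus Hypothesis~\ref{Hyp} holds with this $h$, and $F_0\to0$.
By Theorem~\ref{Thm_Approximation}(2), the correction vanishes over $t=0$ and $t=1$.
\end{proof}

\subsection{The moduli space}

The following is the analytic form of the foundations in \cite{PT,HT}; see \cite[\S3]{Pardon} and Appendix~\ref{Sec_Analytic}.

\begin{prop}\label{Prop_Analytic}
Let $Y\to B$ be a holomorphic submersion of complex manifolds with $3$--dimensional fibres, not necessarily proper.
\begin{enumerate}
\item The stable pairs on the fibres with $\chi(F)=n$ form a Hausdorff complex space $P\to B$, with a universal sheaf $\mathbb F$.
The cycle $[F]$ varies continuously as a current.
\item The pairs which are supported in a given compact subset of $Y$, and whose cycles have area at most a given constant, form a compact set.
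\item $P\to B$ has a relative perfect obstruction theory.
Where $\langle c_1(Y_b),[F]\rangle=v$, it defines a class $[P]^\vir\in\rH^{\rm BM}_{2v+2\dim_\CC B}(P;\ZZ)$.
This class is compatible with base change and with restriction to open subsets of $Y$.
If $B$ is a point and $Y$ is projective, then it is the class of \cite{PT}.
\end{enumerate}
\end{prop}

Let $I$ be a model such that, for every $b\in\Gamma$, $I_b$ is tamed by $\omega$ and $\|I_b-J_b\|_{C^0}\leq\epsilon$.
This holds for all but finitely many members of a convergent sequence.
Choose an open neighbourhood $Y\subset X\times\CC^N$ of $T_0$ on which $I$ is integrable.
Choose it so small that $Y\cap(X\times\RR^N)\subset T_3$ and $I_b$ is tame whenever $Y_b\neq\varnothing$.

Let $P$ be the space of stable pairs on the fibres of $Y\to\CC^N$ with $\chi(F)=n$ and whose cycle has class $\beta$ in $X$.
Define
\[
  \mathfrak s\colon P\to\CC^N,\qquad\mathfrak s(b,F)\coloneqq b-\int_{[F]}\eta,
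  \qquad\text{and}\qquad\mathcal M\coloneqq\mathfrak s^{-1}(0).
\]

\begin{prop}\label{Prop_Compact}
Every pair in $\mathcal M$ is supported in $T_0$, and $\mathcal M$ is compact.
\end{prop}

\begin{proof}
If $\mathfrak s(b,F)=0$, then $b$ is real.
Since $\beta\neq0$, $Y_b$ is non-empty; hence $b\in\Gamma$.
By normalising its components, $[F]$ is an $I_b$--holomorphic cycle.
By Definition~\ref{Def_System}(3), it is supported in $T_0$.
Its area is bounded, because $\omega$ tames the compact family $(I_b)_{b\in\Gamma}$.
Since $\mathcal M$ is closed, Proposition~\ref{Prop_Analytic}(2) finishes the proof.
\end{proof}

The sheaf $\mathbb F$ is a perfect complex on $Y\times_{\CC^N}P$.
This space is an open subset of $X\times P$, and $\supp\mathbb F$ is closed in $X\times P$.
Take the derived tensor product with the sheaf of continuous functions, and extend by zero.
Over a compact polyhedral neighbourhood $\mathcal U$ of $\mathcal M$, the result is represented by a finite complex of topological vector bundles on $X\times\mathcal U$ \cite[Expos\'e II]{SGA6}.
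It therefore defines a map $\mathfrak u\colon\mathcal U\to\Map(X,\BU)$, up to homotopy.

\begin{definition}
Let $\mathfrak t\in\rH^{2N}(\CC^N,\CC^N\setminus\{0\})$ be the orientation class.
By Proposition~\ref{Prop_Compact}, $\mathfrak s^*\mathfrak t$ has compact support in the interior of $\mathcal U$.
Set
\[
  \PT_{n,\beta}(I)\coloneqq\mathfrak u_*\bigl(\mathfrak s^*\mathfrak t\cap[P]^\vir\bigr)\in\rH_{2v}\bigl(\Map(X,\BU);\ZZ\bigr).
\]
\end{definition}

This depends only on the germ of $I$ along $T_0$.
In particular, it is independent of $Y$ and $\mathcal U$.

\begin{prop}\label{Prop_Invariance}
For a convergent sequence of models, $\PT_{n,\beta}(I^j)$ is eventually constant.
Its eventual value depends only on the equivalence class of the tube system.
\end{prop}

\begin{proof}
Consider a homotopy, and let $\tilde I^j$ be as in Proposition~\ref{Prop_Models}(2) with $j$ large.
As above, a small neighbourhood of $\tilde T_0$ gives a moduli space $\tilde P\to\CC^{N+1}$.
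Define
\[
  \tilde{\mathfrak s}(b,t,F)\coloneqq\Bigl(b-\int_{[F]}\eta_{\Re t},\,t\Bigr)\in\CC^{N+1}.
\]
Set $S\coloneqq\{0\}\times[0,1]$.
The proof of Proposition~\ref{Prop_Compact} shows that $\tilde{\mathfrak s}^{-1}(S)$ is compact.

The orientation classes at $(0,0)$ and $(0,1)$ have the same image in $\rH^{2N+2}(\CC^{N+1},\CC^{N+1}\setminus S)$.
Pull this image back by $\tilde{\mathfrak s}$, cap it with $[\tilde P]^\vir$, and push the result to $\Map(X,\BU)$.
By compatibility with base change to $t=0$ and to $t=1$, the outcome equals the invariant of the $j$--th model at either end.
Thus these two invariants agree for all large $j$.

Apply this to the constant homotopy.
The sequences $(I^j)$ and $(I^{j+1})$ show that the invariant is eventually constant.
Two arbitrary sequences show that the eventual value depends only on the tube system.
The general case then shows that it is invariant under homotopy.

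Finally, suppose that $\eta$ takes values in $\RR^{N'}\times\{0\}$.
Convergent sequences of models restrict to convergent sequences of models over $\CC^{N'}$.
The last $N-N'$ components of $\mathfrak s$ are the coordinates defining $\CC^{N'}\subset\CC^N$.
Invariance under restriction follows from compatibility with base change.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_Main}}\label{Sec_Proof}

Define $\PT_{n,\beta}(X,\omega)$ as the invariant of any standard tube system.
By Theorem~\ref{Thm_Systems} and Proposition~\ref{Prop_Invariance}, it is well-defined and satisfies (1).

Suppose that $\omega$ tames an integrable $J$.
Choose a standard system with $J_b=J$, and the constant sequence of models $J\oplus i$.
Then $P$ is an open subset of $P_n(X,\beta)\times\CC^N$.
Its virtual class is the restriction of $[P_n(X,\beta)]^\vir\times[\CC^N]$.
By Definition~\ref{Def_System}(3), $P$ contains the whole graph of $F\mapsto\int_{[F]}\eta$, and this graph is $\mathcal M$.
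On $P_n(X,\beta)\times\CC^N$, the homotopy $b-t\int_{[F]}\eta$ has compact zero set and joins $\mathfrak s$ to the projection.
This proves (2).

Suppose that $\PT_{n,\beta}(X,\omega)\neq0$, and let $J$ be tame.
Then $\mathcal M\neq\varnothing$ for all sufficiently accurate models of a standard system.
By Theorem~\ref{Thm_Systems}(1), there are structures $J_l\to J$ in $C^0$ and $J_l$--holomorphic cycles $z_l$ of class $\beta$.
Their masses $\mathbf M(z_l)$ are bounded.
By the Federer--Fleming compactness theorem, a subsequence converges to a closed integral current $z$ of class $\beta$.
The form $\varsigma\coloneqq g(J\cdot,\cdot)$ has comass one, and $\mathbf M(z_l)\leq(1+o(1))\,z_l(\varsigma)$.
Hence $\mathbf M(z)\leq z(\varsigma)$, and $z$ is semi-calibrated by $\varsigma$.
By the regularity theorem of De Lellis, Spadaro, and Spolaor, in the form stated in \cite[\S3.3]{DW2}, every such current with compact support is a $J$--holomorphic cycle.
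This proves (3).
\qed

\appendix
\section{Stable pairs in analytic families}\label{Sec_Analytic}

This appendix derives Proposition~\ref{Prop_Analytic} by adapting the algebraic theory.
The point is that every sheaf which is pushed forward has proper support, and that compact curves are projective.

\paragraph{Charts.}
Let $C\subset Y_b$ be a compact curve.
Choose disjoint germs of hypersurfaces in $Y$, one transverse to each component of $C$.
On a small neighbourhood of $C$ they form a closed divisor, whose line bundle $\mathcal L$ is ample on $C$.

Let $(F,s)$ be a pair supported on $C$.
For large $m$, $F\otimes\mathcal L^m$ is globally generated and has no first cohomology.
These conditions, purity, and finiteness of the cokernel are open in flat families with proper support.
A basis of $\rH^0(F\otimes\mathcal L^m)\cong\CC^d$ gives a point in the relative Douady space of quotients of $(\mathcal L^{-m})^{\oplus d}$ \cite{Pourcin}.
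Over this space, the sections of $F$ are represented locally by the kernel of a map of vector bundles.
Thus nearby pairs, together with a basis, are represented by a complex space.
Pairs have no automorphisms, so $\mathrm{GL}_d(\CC)$ acts freely on it.
Local slices for this action are \'etale charts for the moduli problem.

\paragraph{Compactness and separation.}
Let $z$ be a cycle with support $C$.
Let $Z$ be a small neighbourhood of $z$ in Barlet's space of cycles in the fibres.
A flat family over a reduced base, with cycles in $Z$, induces a holomorphic map to $Z$ \cite{Barlet}.

Let $\Sigma\subset Y\times_BZ$ be the support of the universal cycle.
Let $\Sigma_m$ be defined by the $m$--th power of its ideal, where $m$ bounds all multiplicities occurring in $Z$.
A pure sheaf with cycle $z'\in Z$ is a module over the fibre of $\Sigma_m$ at $z'$.
The map $\Sigma_m\to Z$ is proper, and $\mathcal L$ is ample on its central fibre.
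After shrinking $Z$, a power of $\mathcal L$ therefore embeds $\Sigma_m$ in some $\mathbf P^k\times Z$.

The stable pairs on $\mathbf P^k$ with a fixed Hilbert polynomial form a projective scheme $P'$ \cite{LePotier}.
Let $R\subset P'\times Z$ be the closed subspace on which the sheaf is a module over $\Sigma_m$.
It is Hausdorff and proper over $Z$.
It carries a family which contains every pair with $\chi(F)=n$ and cycle in $Z$.
Conversely, the reductions of the charts map to $R$, and two points have the same image exactly when the pairs are isomorphic.
Hence the charts glue to a Hausdorff complex space, and its cycle map is proper.
This proves (1).
By Bishop's theorem \cite{Bishop}, cycles of bounded area in a compact set form a compact set.
This proves (2).

\paragraph{The obstruction theory.}
Let $\pi\colon Y\times_BP\to P$ be the projection.
Set $\mathbb I\coloneqq(\mathcal O\to\mathbb F)$ and $\mathbb H\coloneqq R\mathcal Hom(\mathbb I,\mathbb I)_0$.
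The complex $\mathbb H$ is perfect and vanishes away from $\supp\mathbb F$.
By Grauert's theorem, $R\pi_*\mathbb H$ is perfect.

On a fibre, $\mathcal Ext^{<0}(\mathbb I,\mathbb I)=0$ and $\mathcal Hom(\mathbb I,\mathbb I)=\mathcal O$.
This follows from the triangle $\mathbb I\to\mathcal O\to F$ and the purity of $F$.
By Serre duality, which applies because the support is compact, the fibres of $R\pi_*\mathbb H$ have cohomology only in degrees $1$ and $2$.
The Atiyah class on complex spaces \cite{BuFl} and relative duality with proper supports \cite{RR} define
\[
  R\pi_*(\mathbb H\otimes\omega_\pi)[2]\to\mathbb L_{P/B}
\]
by the formula of \cite[\S4]{HT}.

Whether this is an obstruction theory can be tested on small extensions of Artinian bases.
For these, the product of the Atiyah and Kodaira--Spencer classes is the obstruction to extending a perfect complex, and the extensions form a torsor under $\mathrm{Ext}^1$ \cite[\S3]{HT}.
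The proof of this statement is homological algebra with the conormal sequences of an embedding in a smooth space, and applies unchanged to complex spaces.
Passing to trace-free parts, as in \cite[\S4]{HT}, gives the deformation theory of $\mathbb I$ with trivialised determinant.

It remains to see that these deformations are precisely those of the pair; cf.\ \cite[Theorem 2.7]{PT}.
Let $C=\supp F$, and let $Q$ be the cokernel of the section.
The triangle $F^\vee\to\mathcal O\to\mathbb I^\vee$ shows that the local cohomology sheaves $\mathcal H^j_C(\mathbb I^\vee)$ vanish for $j\leq0$, and that
\[
  \mathcal H^1_C(\mathbb I^\vee)=\ker\bigl(\mathcal Ext^2(F,\mathcal O)\to\mathcal H^2_C(\mathcal O)\bigr)=\mathcal Ext^2(Q,\mathcal O)=0.
\]
By d\'evissage, the same holds for any Artinian deformation $\mathbb I'$.
Away from $C$, a trivialisation of the determinant is an isomorphism $\mathbb I'\cong\mathcal O$.
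It therefore extends uniquely to a morphism $\mathbb I'\to\mathcal O$.
The cone of this morphism restricts to the sheaf $F$, so it is a flat sheaf, and it comes with a section.
This inverts the passage from pairs to complexes.

A relative perfect obstruction theory on a complex space defines a Borel--Moore class which is compatible with base change \cite{BeFa}, \cite[\S3.3]{Pardon}.
For projective $Y$, all of the above is the analytification of the construction in \cite{PT}.
This proves (3).

\end{document}
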